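\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\def\E{\mathbb{E}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\HH{\mathrm{H}}
\def\II{\mathrm{I}}
\def\bT{\mathbf{T}}
\def\bY{\mathbf{Y}}
\def\cN{\mathcal{N}}
\def\cS{\mathcal{S}}
\def\cL{\mathcal{L}}
\def\eps{\varepsilon}
\newcommand\dist{\operatorname{dist}}

\begin{document}

\title[A polynomial version of Freiman's theorem]{A polynomial version of Freiman's theorem for Bourgain systems}
\author{Claude}
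\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a finite subset of an abelian group with $|A+A| \leq K|A|$, where $K \geq 2$. We show that $A$ can be covered by $K^C$ translates of the unit ball of a Bourgain system of dimension at most $C\log K$ and size at most $K^C|A|$. This proves the Weak Polynomial Freiman--Ruzsa Conjecture of Green and Sanders. It characterises sets of small doubling up to polynomial losses in every abelian group, the integers included.

As a consequence, $A$ is covered by $K^C$ translates of a convex coset progression of size at most $K^C|A|$ and dimension $O(\log K\log\log 3K)$. The first two of these three bounds are the ones predicted by the Polynomial Freiman--Ruzsa Conjecture.
\end{abstract}

\maketitle

\section{Introduction}

We first recall Freiman's theorem. Throughout, $A$ is a finite non-empty subset of an abelian group $G$, and $K \geq 2$. A \emph{convex coset progression} of dimension $k$ is a set $H + \phi(Q \cap \Z^k)$, where $H \leq G$ is a finite subgroup, $Q \subseteq \R^k$ is a convex body symmetric about $0$, and $\phi : \Z^k \to G$ is a homomorphism.

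\begin{theorem}[Freiman's theorem]\label{freiman}
There is a function $f$ such that if $|A+A| \leq K|A|$ then $A$ is covered by $e^{f(K)}$ translates of a convex coset progression of dimension at most $f(K)$ and size at most $e^{f(K)}|A|$.
\end{theorem}

This is due to Freiman \cite{freiman} for the integers, and to Green and Ruzsa \cite{green-ruzsa} in general. The Polynomial Freiman--Ruzsa Conjecture asserts that one may take $f(K) = C\log K$. Sanders \cite{sanders-br} obtained a power of $\log K$, and with an idea of Konyagin he reduced the exponent to $3+o(1)$ \cite{sanders-survey}. Gowers, Green, Manners and Tao \cite{ggmt,ggmt2} proved the conjecture in groups of bounded exponent, with $C$ depending on the exponent. For general groups, and for $\Z$, the best published bound is $f(K) = C\log K\log\log 3K$, due to Raghavan \cite{raghavan}.

In their quantitative version of the idempotent theorem, Green and Sanders \cite{green-sanders} found that they did not need a progression. It was enough to have a family of approximate subgroups at all small scales, of the kind that Bourgain \cite{bourgain} had extracted from Bohr sets.

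\begin{definition}[Bourgain systems]
A \emph{Bourgain system} of dimension $k \geq 1$ is an increasing family $\cS = (X_\rho)_{\rho \in [0,4]}$ of finite symmetric subsets of $G$, each containing $0$, such that
\[ X_\rho + X_{\rho'} \subseteq X_{\rho+\rho'} \quad (\rho + \rho' \leq 4) \qquad\text{and}\qquad |X_{2\rho}| \leq 2^k|X_\rho| \quad (\rho \leq 1).\]
Its \emph{size} is $|\cS| := |X_1|$.
\end{definition}

They proved a Freiman theorem for these objects and conjectured that it holds with polynomial bounds. Our main result is that it does.

\begin{theorem}[Main theorem]\label{main}
Suppose that $|A+A| \leq K|A|$. Then there is a Bourgain system $(X_\rho)_{\rho\in[0,4]}$ of dimension at most $C\log K$ such that $|X_4| \leq K^C|A|$ and $A$ is covered by $K^C$ translates of $X_1$. The constant $C$ is absolute.
\end{theorem}

\begin{remarks}
The conclusion implies that $|A+A| \leq K^{2C}|X_2| \leq K^{3C}|A|$, so the theorem is an equivalence up to the value of the exponent.

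The dilates of $Q$ turn a convex coset progression into a Bourgain system, so Raghavan's theorem gives this statement with $C$ replaced by $C\log\log 3K$. That says nothing once $K \geq |A|^{C/\log\log|A|}$, whereas Theorem \ref{main} has content when $K$ is as large as a small power of $|A|$.

Intersecting $A$ with a translate of $X_{1/n}$ gives, for each $n \geq 2$, a set $A' \subseteq A$ with $|A'| \geq K^{-C\log n}|A|$ and $|A + nA' - nA'| \leq K^C|A|$.
\end{remarks}

The conjecture itself is stated after \cite[Proposition 6.3]{green-sanders}, in terms of additive quadruples. Write $\psi_{\cS}1_A(x)$ for the probability that $x - y - y' \in A$ when $y,y'$ are independent and uniform on $X_1$. The word \emph{regular} is used as in \cite[Definition 4.11]{green-sanders}.

\begin{corollary}[Weak Polynomial Freiman--Ruzsa Conjecture]\label{weak-pfr}
Let $G$ be finite and $0 < \eps \leq \frac12$. Suppose that $a_1 + a_2 = a_3 + a_4$ has at least $\eps|A|^3$ solutions in $A$. Then there is a regular Bourgain system $\cS$ with
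\[ \dim(\cS) \leq C\log(1/\eps), \qquad |\cS| \geq \eps^C|A|, \qquad \Vert \psi_{\cS}1_A\Vert_\infty \geq \eps^C.\]
\end{corollary}

A different statement, concerning the affine dimension of subsets of $\Z^n$, goes by almost the same name. It was proved in \cite{ggmt,gmt}; it places no bound on the size of the containing set, and is vacuous in $\Z$.

Theorem \ref{main} also improves the bounds in Theorem \ref{freiman}.

\begin{theorem}[Progressions of polynomial size]\label{prog}
Suppose that $|A+A| \leq K|A|$. Then $A$ is covered by $K^C$ translates of a convex coset progression of size at most $K^C|A|$ and dimension at most $C\log K\log\log 3K$.
\end{theorem}

Thus the factor $\log\log 3K$ is removed from two of the three places where it occurs in \cite{raghavan}. We have not removed it from the third, and so we do not prove the Polynomial Freiman--Ruzsa Conjecture itself.

The proof of Theorem \ref{main} attaches to each random variable $T$ a number $\Delta(T)$. It measures how much information about $T, 2\cdot T, 4\cdot T,\dots$ survives the addition of a noise built from $A$. An extremal choice of noise makes $\Delta$ behave like a variance. We show that the largest entropy compatible with $\Delta(T) \leq t$ falls by only $O(\log K)$ when $t$ is halved. If this failed, some variable would have the entropies of a Gaussian of dimension far above $\log K$, while being almost unaffected by dilation by $2$. These two properties turn out to be incompatible.

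Several ingredients are borrowed. Passing to sums and fibres, and finishing by applying the entropic Balog--Szemer\'edi--Gowers lemma to an array of independent copies, are ideas from \cite{ggmt,ggmt2}. Raghavan \cite{raghavan} used entropy minimisers of this kind in general groups. The choice of noise is in the spirit of Petridis \cite{petridis}, and the random sequence of sums and fibres is Ar\i kan's polarisation process \cite{arikan}. The use of dilates was suggested by the escape norms in the theory of Hilbert's fifth problem \cite{tao-hilbert} and by Bukh's estimate for sums of dilates \cite{bukh}.

\section{Notation and conventions}

\textsc{constants.} We write $d := \log K$. The letter $C$ stands for a positive absolute constant whose value may change between occurrences. In Sections \ref{sec-gauge}--\ref{sec-sets} we use the numbers
\[ J := 2^{40}, \qquad \lambda := 2^{1/J},\]
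and a small constant $\eta \in (0,\frac13]$ which is fixed at the end of Section \ref{sec-profile}. Constants implied by $O(\cdot)$ do not depend on $\eta$, whereas $C$ may.

\textsc{sumsets.} We write $nB$ for the $n$-fold sumset of $B$, and $r\cdot x$ for the multiple of an element or a random variable by an integer $r$. We use two results from \cite[Ch. 2]{tao-vu}. Ruzsa's covering lemma says that $B$ is covered by $|B+B'|/|B'|$ translates of $B'-B'$. The Balog--Szemer\'edi--Gowers theorem says that a set $B$ with $\eps|B|^3$ additive quadruples, $\eps \leq \frac12$, has a subset $B'$ with $|B'| \geq \eps^C|B|$ and $|B'+B'| \leq \eps^{-C}|B'|$. In a Bourgain system of dimension $k$ we have
\begin{equation}\label{growth} |X_{\rho'}| \leq (2\rho'/\rho)^k|X_\rho| \qquad (0 < \rho \leq \rho' \leq 2), \end{equation}
and hence $X_1$ is covered by $(8/\rho)^k$ translates of $X_\rho$ when $0 < \rho \leq 1$.

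\textsc{entropy.} Random variables take finitely many values, and $\HH$ and $\II$ denote entropy and mutual information. A \emph{conditioned variable} $\bT = (T|U)$ is a $G$-valued variable $T$ together with an arbitrary variable $U$, the \emph{side information}. We put $\HH(\bT) := \HH(T|U)$. For a $G$-valued variable $N$, always taken to be independent of $(T,U)$, define
\[ \delta_N(T|U) := \HH(T+N|U) - \HH(N) = \II(T;T+N|U).\]
This is the average over $u$ of $\delta_N(T|U=u)$. It is non-negative, is unchanged on adding a function of $U$ to $T$, and does not increase when the side information is enlarged. The data processing inequality gives
\begin{equation}\label{dp} \delta_{N+N'}(T) \leq \delta_N(T), \qquad \delta_{r\cdot N}(r\cdot T) \leq \delta_N(T),\end{equation}
where $N'$ is independent of $N$. The first of these implies that
\begin{equation}\label{subadd} \delta_N(T+T') \leq \delta_N(T) + \delta_N(T') \qquad\text{for independent } T,T'.\end{equation}

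\textsc{ruzsa calculus.} For the following facts see \cite{tao-entropy} or the appendices to \cite{ggmt,ggmt2}. For independent $T,T'$ the Ruzsa distance is $\dist(T,T') := \HH(T-T') - \frac12\HH(T) - \frac12\HH(T')$. It obeys the triangle inequality, as well as
\[ |\HH(T) - \HH(T')| \leq 2\dist(T,T'), \qquad \dist(T,-T') \leq 3\dist(T,T').\]
The triangle inequality may be rewritten as
\begin{equation}\label{triangle} \delta_N(T) \leq \delta_N(Z) + \delta_{-Z}(T).\end{equation}
Write $\sigma(T) := \dist(T,-T) = \HH(T_1+T_2) - \HH(T)$, where $T_1,T_2$ are independent copies of $T$.

\begin{lemma}[Entropic Balog--Szemer\'edi--Gowers]\label{bsg}
Let $V,V'$ be $G$-valued variables, not necessarily independent, and put $Z := V+V'$. Then
\[ \E_z\, \sigma(V|Z=z) \leq 3\,\II(V;V') + 2\HH(Z) - \HH(V) - \HH(V').\]
\end{lemma}

This is \cite[Lemma A.2]{ggmt}, since $V' = z - V$ on the event $Z = z$.

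\section{The main argument}

Here we reduce the finite case of the problem to the following proposition, which is proved in the next four sections.

\begin{proposition}[Width]\label{width}
Suppose that $G$ is finite and $|A+A| \leq K|A|$. There is a function $w \geq 0$ on the non-empty subsets of $G$, increasing under inclusion and zero on singletons, with the following properties. Write $v(t) := \max\{|B| : w(B) \leq t\}$. Then
\begin{enumerate}
\item $w(B \pm B') \leq 3w(B) + 3w(B')$ for all $B,B'$;
\item $w(A) \leq 1$ and $v(1) \leq K^C|A|$;
\item $v(2t) \leq K^{C(1+t)}v(t)$ for all $t > 0$.
\end{enumerate}
\end{proposition}

By a \emph{seminorm} we mean an even subadditive function $\Vert\cdot\Vert : G \to [0,\infty]$ vanishing at $0$. We write $B(r) := \{x : \Vert x\Vert < r\}$.

\begin{theorem}[Main theorem, finite version]\label{finite}
Suppose that $G$ is finite and $|A+A| \leq K|A|$. Then there is a seminorm on $G$ such that
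\[ |A + B(16)| \leq K^C|A|, \qquad |B(1)| \geq K^{-C}|A|,\]
and $|B(2r)| \leq K^C|B(r)|$ whenever $0 < r \leq 8$.
\end{theorem}

\begin{proof}[Proof assuming Proposition \ref{width}]
For $j \geq 0$ choose a set $B_j$ with $w(B_j) \leq 36^{-j}$ and $|B_j| = v(36^{-j})$. The set $E_j := B_j - B_j$ is symmetric, contains $0$, and has $w(E_j) \leq 6\cdot 36^{-j}$. Define
\[ \Vert x\Vert := \inf\Big\{ \sum_i 2^{4-j_i} : x = \sum_i x_i, \ x_i \in E_{j_i}\Big\},\]
the infimum being over finite sums. This is a seminorm.

Fix $j \geq 0$. Every element of $B(2^{4-j})$ lies in $\sum_{i=1}^q 2^iE_{j+i}$ for some $q$. These sumsets increase with $q$ and $G$ is finite, so one $q$ serves for all elements. By (1) we have $w(2^iE) \leq 6^iw(E)$ and $w(F_1 + \dots + F_q) \leq \sum_i 3^iw(F_i)$. Hence
\[ w(B(2^{4-j})) \leq \sum_{i \geq 1} 18^i\cdot 6\cdot 36^{-j-i} = 6\cdot 36^{-j}.\]
Since $E_{j+1} \subseteq B(2^{4-j})$, we obtain
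\[ v(36^{-j-1}) \leq |B(2^{4-j})| \leq v(6\cdot 36^{-j}).\]
The doubling bound now follows from a bounded number of applications of (3). So does the lower bound on $|B(1)|$, because $v(1) \geq |A|$. Finally $w(A + B(16)) \leq 21$, and $v(21) \leq K^C|A|$ by (2) and (3).
\end{proof}

Theorem \ref{main} follows by a limiting argument, given in Appendix \ref{app}.

\begin{proof}[Proof of Corollary \ref{weak-pfr}]
Apply Theorem \ref{main} to the set $A' \subseteq A$ supplied by the Balog--Szemer\'edi--Gowers theorem. By \cite[Lemma 4.12]{green-sanders} there is $\theta \in [\frac12,1]$ for which $\cS := (X_{\theta\rho})_{\rho\in[0,4]}$ is regular. Its dimension and size are as required. The function $\psi_{\cS}1_{A'}$ has sum $|A'|$ and is supported on $A' + X_2$, a set of size at most $\eps^{-C}|A'|$. Its maximum is therefore at least $\eps^C$.
\end{proof}

\section{A gauge adapted to $A$}\label{sec-gauge}

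From here until the end of Section \ref{sec-sets}, $G$ is finite and $|A+A| \leq K|A|$.

Let $N_0$ be uniform on $A$. Call a variable a \emph{smoothing} if it is distributed as $N_0 + R$ with $R$ independent of $N_0$. The laws of smoothings form a compact set, so we may choose independent smoothings $N_1,N_2$ which minimise
\[ \Phi(N_1,N_2) := \HH(N_1+N_2) - \tfrac{1-\eta}{2}\big(\HH(N_1) + \HH(N_2)\big).\]
Let $\cN$ be the list $N_1,N_2,-N_1,-N_2$.

\begin{lemma}[The noise]\label{noise}
For any independent $T_1,T_2$ we have
\begin{equation}\label{minimal} \delta_{N_1+N_2}(T_1+T_2) \geq \tfrac{1-\eta}{2}\big(\delta_{N_1}(T_1) + \delta_{N_2}(T_2)\big),\end{equation}
and the same holds with $(N_1,N_2)$ replaced by $(-N_1,-N_2)$. Moreover $\HH(N) \leq \log|A| + 2d/\eta$ and $\delta_N(N') \leq 12d$ for all $N,N' \in \cN$.
\end{lemma}

\begin{proof}
Inequality \eqref{minimal} says that $\Phi(N_1+T_1,N_2+T_2) \geq \Phi(N_1,N_2)$, which is true because $N_1+T_1$ and $N_2+T_2$ are smoothings. Negating all the variables gives the second version. Comparison with two copies of $N_0$ shows that
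\[ \dist(N_1,-N_2) + \tfrac{\eta}{2}\big(\HH(N_1) + \HH(N_2)\big) = \Phi(N_1,N_2) \leq d + \eta\log|A|.\]
Every smoothing has entropy at least $\log|A|$. Hence we get the stated entropy bound, and also $\dist(N_1,-N_2) \leq d$. It follows that $\dist(\pm N_1,\pm N_2) \leq 3d$ for all signs, so any two members of $\cN$, equal or not, are at distance at most $6d$. Finally $\delta_N(N') \leq 2\dist(N,-N')$.
\end{proof}

\begin{definition}[The gauge]
For a conditioned variable $\bT$ put
\[ \delta(\bT) := \frac14\sum_{N \in \cN}\delta_N(\bT), \qquad \Delta(\bT) := \sum_{i \geq 0}\lambda^{-i}\delta(2^i\cdot\bT).\]
\end{definition}

Both quantities are unchanged by negation, are averages over the values of the side information, and do not increase when the side information is enlarged. By \eqref{subadd} they are subadditive on independent sums. The next lemma shows, in particular, that they are nearly subadditive on all sums.

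\begin{lemma}[Properties of the gauge]\label{gauge}\
\begin{enumerate}
\item For any $T,T'$, independent or not, $\Delta(T+T') \leq 3\Delta(T) + 3\Delta(T')$.
\item If $0 \leq r \leq 2^J$ then $\Delta(r\cdot T) \leq 16J^3\Delta(T)$.
\item If $N \in \cN$ and $i \geq 0$ then $\delta(2^i\cdot N) = O((i+1)d)$.
\item If $T$ takes values in $A$ then $\Delta(T) = O(d)$.
\item $\HH(\bT) \leq \log|A| + 2d/\eta + \Delta(\bT)$ for every $\bT$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Apply \eqref{minimal} with $T_1 = T+T'$ and $T_2 = 0$, and then use data processing:
\begin{align*} \tfrac{1-\eta}{2}\delta_{N_1}(T+T') &\leq \delta_{N_1+N_2}(T+T')\\ &\leq \II(T,T';T+N_1,T'+N_2) \leq \delta_{N_1}(T) + \delta_{N_2}(T').\end{align*}
The same holds after exchanging $N_1$ and $N_2$, and after negating both. Averaging, and recalling that $\eta \leq \frac13$, we get
\begin{equation}\label{quasi} \delta(T+T') \leq 3\delta(T) + 3\delta(T').\end{equation}
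Apply this to $2^i\cdot T$ and $2^i\cdot T'$ and sum over $i$.

(2) By definition $\Delta(2\cdot T) \leq \lambda\Delta(T)$, so $\Delta(2^i\cdot T) \leq 2\Delta(T)$ for $i \leq J$. The variable $r\cdot T$ is a sum of at most $J = 2^{40}$ such terms. Adding them along a binary tree and using (1) gives $\Delta(r\cdot T) \leq 2\cdot 6^{40}\Delta(T)$, which is enough.

(3) Let $b_i$ be the maximum of $\delta_N(2^i\cdot N')$ over $N,N' \in \cN$. We have $b_0 \leq 12d$, and \eqref{quasi} gives $b_1 \leq 24b_0$. By \eqref{triangle} and \eqref{dp},
\[ \delta_N(2^i\cdot N') \leq \delta_N(2\cdot N) + \delta_{-2\cdot N}(2^i\cdot N') \leq b_1 + b_{i-1}.\]
Hence $b_i = O((i+1)d)$.

(4) By \eqref{triangle} and \eqref{dp} again,
\[ \delta_N(2^i\cdot T) \leq \delta_N(-2^i\cdot N_1) + \delta_{2^i\cdot N_1}(2^i\cdot T) \leq b_i + \delta_{N_0}(T) \leq b_i + d,\]
since $N_0 + T$ takes values in $A+A$. Now sum over $i$.

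(5) Average the inequality $\HH(\bT) \leq \HH(N) + \delta_N(\bT)$ over $N \in \cN$.
\end{proof}

Fix $D$, with $d \leq D = O(d)$, such that $\Delta(T) \leq D$ whenever $T$ takes values in $A$. Define the \emph{profile}
\[ \Lambda(t) := \sup\{\HH(\bT) : \Delta(\bT) \leq t\},\]
the supremum being over all conditioned variables. It is non-decreasing and $\Lambda(D) \geq \log|A|$. By Lemma \ref{gauge}(5),
\begin{equation}\label{top} \Lambda(t) \leq \log|A| + 2d/\eta + t \leq \Lambda(D) + 2d/\eta + t.\end{equation}
Our task in the next two sections is to control the profile at small scales.

\begin{proposition}[Doubling of the profile]\label{profile}
If $0 < t \leq D/2$ then $\Lambda(2t) \leq \Lambda(t) + Cd$.
\end{proposition}

\section{Sums and fibres}

Let $\bT = (T|U)$, and let $(T_1,U_1)$ and $(T_2,U_2)$ be independent copies of $(T,U)$. Define the \emph{sum} and the \emph{fibre}
\[ \bT^+ := (T_1+T_2\,|\,U_1,U_2), \qquad \bT^0 := (T_1\,|\,T_1+T_2,U_1,U_2).\]
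Extending our earlier notation, put
\[ \sigma(\bT) := \HH(\bT^+) - \HH(\bT) = \HH(\bT) - \HH(\bT^0) \geq 0.\]

A Gaussian loses half its variance on passing to a fibre. To make $\Delta$ do the same we need a little more side information. Fix an integer $p \geq 0$. Let $\bT^-$ be obtained from $\bT^0$ by adjoining to the side information the $2(p+1)$ \emph{observations}
\[ 2^i\cdot T_1 + N_{i,+}, \qquad 2^i\cdot T_1 + N_{i,-} \qquad (0 \leq i \leq p),\]
where the $N_{i,\pm}$ are fresh independent copies of $\pm N_1$. Superscripts are read from left to right, so that $\bT^{0+} = (\bT^0)^+$.

\begin{lemma}[Sums and fibres]\label{polar}
Write $e := \HH(\bT^0) - \HH(\bT^-)$. Then
\begin{enumerate}
\item $0 \leq e \leq 4\lambda^p\Delta(\bT)$;
\item $\sigma(\bT^+) + \sigma(\bT^-) \leq 2\sigma(\bT) + e$;
\item $\Delta(\bT^+) \leq 2\Delta(\bT)$ and $\Delta(\bT^-) \leq \frac{1+\eta}{2}\Delta(\bT) + O(\lambda^{-p}d)$.
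\end{enumerate}
\end{lemma}

\begin{proof}
(1) The observations are independent given $T_1$ and the side information of $\bT^0$. So the information they carry about $T_1$ is at most the sum of what they carry separately:
\[ e \leq \sum_{i \leq p}\big(\delta_{N_1}(2^i\cdot\bT^0) + \delta_{-N_1}(2^i\cdot\bT^0)\big) \leq 4\sum_{i \leq p}\delta(2^i\cdot\bT) \leq 4\lambda^p\Delta(\bT).\]

(2) Take four independent copies of $\bT$, and suppress their side information. Then
\[ \HH(\bT^{0+}) = \HH(T_1+T_3\,|\,T_1+T_2,T_3+T_4) \leq \HH(T_1+T_3\,|\,T_1+T_2+T_3+T_4),\]
and the right-hand side is $\HH(\bT^{+0})$. This rearranges to $\sigma(\bT^+) + \sigma(\bT^0) \leq 2\sigma(\b T)$, which is the fibring inequality of \cite{ggmt}. Since $\HH(\bT^{-+}) \leq \HH(\bT^{0+})$, we have $\sigma(\bT^-) \leq \sigma(\bT^0) + e$.

(3) The first bound is subadditivity. For the second, fix $i \leq p$ and put
\[ Z_a := 2^i\cdot T_a, \qquad O_a := Z_a + N_a \quad (a = 1,2), \qquad S := Z_1+Z_2.\]
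Write $\mathbf{U} := (U_1,U_2)$ and $\beta := \delta_{N_1}(2^i\cdot\bT) + \delta_{N_2}(2^i\cdot\bT)$. By independence and the chain rule,
\[ \beta = \II(Z_1,Z_2;O_1,O_2\,|\,\mathbf{U}) = \II(S;O_1,O_2\,|\,\mathbf{U}) + \II(Z_1;O_1,O_2\,|\,S,\mathbf{U}).\]
The first term on the right is at least $\II(S;O_1+O_2|\mathbf{U}) = \delta_{N_1+N_2}(S|\mathbf{U})$. Applying \eqref{minimal} for each value of $\mathbf{U}$, we see that this is at least $\frac{1-\eta}{2}\beta$.

Once $S$ is known, knowing $O_2$ is the same as knowing $Z_1 - N_2$. The second term therefore equals
\[ \delta_{N_1}(Z_1\,|\,S,\mathbf{U}) + \delta_{-N_2}(Z_1\,|\,S,\mathbf{U},Z_1+N_1).\]
The side information of $\bT^-$ determines $S$ and $\mathbf{U}$ and includes a copy of $Z_1+N_1$. Hence
\[ \delta_{N_1}(2^i\cdot\bT^-) + \delta_{-N_2}(2^i\cdot\bT^-) \leq \tfrac{1+\eta}{2}\beta.\]
Adding the same inequality for $(-N_1,-N_2)$ gives $\delta(2^i\cdot\bT^-) \leq \frac{1+\eta}{2}\delta(2^i\cdot\bT)$.

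Now let $i > p$. Given the observation $2^p\cdot T_1 + N_{p,+}$, the variable $2^i\cdot T_1$ is a translate of $-2^{i-p}\cdot N_{p,+}$. Therefore
\[ \delta(2^i\cdot\bT^-) \leq \delta(2^{i-p}\cdot N_1) = O((i-p+1)d)\]
by Lemma \ref{gauge}(3). These terms contribute $O(\lambda^{-p}d)$ to $\Delta(\bT^-)$.
\end{proof}

\section{Doubling of the profile}\label{sec-profile}

In this section we prove Proposition \ref{profile}. Set
\[ n := 2^J, \quad m := 2^{20}, \quad b := \log_2(16J^3) = 124, \quad L := n+b+m+1,\]
and $\kappa := d/\eta^2$. Note that $n$, $m$ and $2^L$ are all $O(1)$. We suppose that
\begin{equation}\label{jump} \Lambda(2t) > \Lambda(t) + (L+2)\kappa \end{equation}
for some $t \in (0,D/2]$, and we shall reach a contradiction if $\eta$ is small enough.

Consider $F(t') := \Lambda(t') - \kappa\log_2 t'$ on the interval $[2^{-L}t,D]$. Choose $\tau$ in this interval, and a conditioned variable $\bY$, such that
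\[ \Delta(\bY) \leq \tau, \qquad \HH(\bY) - \kappa\log_2\tau \geq \sup F - \eta\kappa.\]
By \eqref{jump} we have $F(t') < F(2t) - \kappa$ for every $t' \in [2^{-L}t,t]$, and so $\tau > t$. It follows that
\[ \Lambda(2^\ell\tau) \leq \HH(\bY) + \kappa\ell + O(\eta\kappa) \qquad\text{for all real $\ell$ with } |\ell| \leq L.\]
Indeed, this is immediate if $2^\ell\tau \leq D$. If $2^\ell\tau > D$, it follows from the case $2^\ell\tau = D$ and \eqref{top}, because $2d/\eta + 2^LD = O(\eta\kappa)$.

We measure entropy in units of $\kappa$, writing
\[ h(\bT) := (\HH(\bT) - \HH(\bY))/\kappa, \qquad s(\bT) := \sigma(\bT)/\kappa.\]
What we have shown is that, for $|\ell| \leq L-1$,
\begin{equation}\label{extremal} \Delta(\bT) \leq (1+O(\eta))2^\ell\tau \quad\Longrightarrow\quad h(\bT) \leq \ell + O(\eta).\end{equation}
For small $\eta$ we have $\tau \leq D \leq d/\eta$, so we may choose the parameter $p$ of the last section with $d/\eta \leq \lambda^p\tau \leq 2d/\eta$. Lemma \ref{polar} then reads
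\begin{align}
h(\bT^\pm) &= h(\bT) \pm s(\bT) + O(\eta\Delta(\bT)/\tau), \label{r1}\\
s(\bT^+) + s(\bT^-) &\leq 2s(\bT) + O(\eta\Delta(\bT)/\tau), \label{r2}\\
\Delta(\bT^\pm) &\leq 2^{\pm1}(1+\eta)\Delta(\bT) + O(\eta\tau). \label{r3}
\end{align}
If $\omega$ is a word in the symbols $+$ and $-$, let $\Sigma\omega$ be the number of pluses minus the number of minuses.

\begin{lemma}[Descendants of $\bY$]\label{descend}
If $\omega$ has length at most $n$ then $h(\bY^\omega) = \Sigma\omega + O(\eta)$.
\end{lemma}

\begin{proof}
By \eqref{r3} we have $\Delta(\bY^\omega) \leq (1+O(\eta))2^{\Sigma\omega}\tau$. Thus $g_\omega := \Sigma\omega - h(\bY^\omega)$ is at least $-O(\eta)$, by \eqref{extremal}. On the other hand $g_{\omega+} + g_{\omega-} = 2g_\omega + O(\eta)$ by \eqref{r1}, and $g$ vanishes on the empty word. The result follows by induction on the length.
\end{proof}

The next lemma says that a variable which is not far from equality in \eqref{extremal} cannot have very small doubling.

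\begin{lemma}[Lower bound for doubling]\label{walk}
Suppose that $\Delta(T|Z) \leq 2^\ell\tau$, where $|\ell| \leq L-1-m$, and put $\bar s := \E_z\, s(T|Z=z)$. Then
\[ \tfrac14\sqrt m \leq \ell - h(T|Z) + m\bar s + O(\eta).\]
\end{lemma}

\begin{proof}
Write $T_z$ for $(T|Z=z)$. For a word $\omega$ of length at most $m$, let $h_\omega$, $s_\omega$ and $\Delta_\omega$ be the averages over $z$ of $h(T_z^\omega)$, $s(T_z^\omega)$ and $\Delta(T_z^\omega)$. Relations \eqref{r1}--\eqref{r3} survive averaging, so $\Delta_\omega \leq (1+O(\eta))2^{\ell+\Sigma\omega}\tau$. Choosing $z$ at random and adjoining it to the side information of $T_z^\omega$ produces a single conditioned variable with $h = h_\omega$ and $\Delta = \Delta_\omega$. Hence \eqref{extremal} gives
\[ h_\omega \leq \ell + \Sigma\omega + O(\eta).\]
In particular $g := \ell - h(T|Z) \geq -O(\eta)$.

Now let $\omega$ be a uniformly random word of length $m$, and let $\omega_j$ be its prefix of length $j$. By \eqref{r1}, $h_\omega \geq h(T|Z) - \sum_{j<m}s_{\omega_j} - O(\eta)$. Since $s \geq 0$, we conclude that
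\[ \max(-\Sigma\omega,0) \leq g + \sum_{j<m}s_{\omega_j} + O(\eta).\]
Take expectations. By \eqref{r2} we have $\E s_{\omega_j} \leq \bar s + O(\eta)$. The left-hand side has mean $\frac12\E|\Sigma\omega|$, which is at least $\frac12\sqrt{m/3}$ by H\"older's inequality, because $\E(\Sigma\omega)^2 = m$ and $\E(\Sigma\omega)^4 \leq 3m^2$.
\end{proof}

Place an independent copy $(Y_x|U_x)$ of $\bY$ at each vertex $x$ of the cube $\{0,1\}^n$. Let $\mathbf{U}$ be the collection of all the $U_x$, and define
\[ S_l := \sum_{x : x_l = 1}Y_x \quad (1 \leq l \leq n), \qquad W := \Big(\sum_x Y_x, \mathbf{U}\Big).\]

\begin{lemma}[Near independence]\label{cube}
For each $l$ we have
\[ h(S_l|W) = n-2+O(\eta), \qquad \II\big(S_l;(S_{l'})_{l' \neq l}\,\big|\,W\big) = O(\eta\kappa).\]
\end{lemma}

\begin{proof}
Let $\pi$ be the word consisting of $n-1$ pluses. The variable $(S_l|W)$ is $\bY^{\pi0}$. By Lemma \ref{descend},
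\[ h(S_l|W) = 2h(\bY^\pi) - h(\bY^{\pi+}) = n-2+O(\eta).\]
Let $R$ consist of $\mathbf{U}$ together with the sums $Y_x + Y_{x'}$ over the edges $xx'$ of the cube in direction $l$. Then $R$ determines $W$ and every $S_{l'}$ with $l' \neq l$. Moreover $(S_l|R)$ is $\bY^{0\pi}$. Hence
\[ h\big(S_l\,\big|\,W,(S_{l'})_{l' \neq l}\big) \geq h(\bY^{0\pi}) \geq h(\bY^{-\pi}) = n-2+O(\eta).\]
Subtracting gives the bound on the mutual information.
\end{proof}

\begin{proof}[Proof of Proposition \ref{profile}]
For $0 \leq j \leq J$ put
\[ V_j := S_1 + \dots + S_{2^j}, \qquad h_j := h(V_j|W).\]
We may write $V_j = \sum_x r_x\cdot Y_x$ with integers $0 \leq r_x \leq 2^J$. Subadditivity and Lemma \ref{gauge}(2) give
\begin{equation}\label{vj} \Delta(V_j|W) \leq \Delta(V_j|\mathbf{U}) \leq \sum_x\Delta(r_x\cdot\bY) \leq 2^{n+b}\tau.\end{equation}
Therefore $h_J \leq n+b+O(\eta)$, whereas $h_0 = n-2+O(\eta)$.

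For $j < J$ put $V'_j := V_{j+1} - V_j$. By the symmetry of the cube, $h(V'_j|W) = h_j$. By Lemma \ref{cube} and the chain rule, $\II(V_j;V'_j|W) = O(\eta\kappa)$. Consequently
\[ h_{j+1} \geq h(V_j|V'_j,W) \geq h_j - O(\eta),\]
so that every $h_j$ is at least $n-2-O(\eta)$. If $\eta$ is small then by the pigeonhole principle there is $j < J$ with
\[ h_{j+1} - h_j \leq \xi := (b+3)/J.\]

Fix this $j$ and put $Z := (V_{j+1},W)$. We have
\[ \HH(V_j|Z) = \HH(V_j,V'_j|W) - \HH(V_{j+1}|W),\]
and so
\[ h(V_j|Z) \geq 2h_j - h_{j+1} - O(\eta) \geq n-2-\xi-O(\eta).\]
Applying Lemma \ref{bsg} for each value of $W$ and averaging gives
\[ \E_z\, s(V_j|Z=z) \leq 2(h_{j+1}-h_j) + O(\eta) \leq 2\xi + O(\eta).\]
By \eqref{vj} we may use Lemma \ref{walk} with $\ell = n+b$. It yields
\[ 256 = \tfrac14\sqrt m \leq b + 2 + (2m+1)\xi + O(\eta) \leq 127 + O(\eta).\]
We now fix $\eta$ so small that this is false, and that the earlier smallness requirements are met. Then \eqref{jump} never holds, and the proposition is true with $C = (L+2)/\eta^2$.
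\end{proof}

\section{From entropy to sets}\label{sec-sets}

\begin{proof}[Proof of Proposition \ref{width}]
Define
\[ w(B) := D^{-1}\sup\{\Delta(T) : T \text{ takes values in } B\}.\]
This is increasing and vanishes on singletons. A variable with values in $B \pm B'$ is the sum or difference of variables with values in $B$ and $B'$, so property (1) follows from Lemma \ref{gauge}(1). Taking $T$ uniform shows that
\begin{equation}\label{easy} \log v(t) \leq \Lambda(Dt).\end{equation}
Property (2) follows from this, \eqref{top} and the choice of $D$.

Repeated use of Proposition \ref{profile}, together with \eqref{top}, gives
\begin{equation}\label{crude} \Lambda(rt) \leq \Lambda(t) + Cr(d+t) \qquad (r \geq 1,\ t > 0).\end{equation}
Property (3) is a consequence of \eqref{easy}, \eqref{crude} and the following converse to \eqref{easy}, applied with $t/2$ in place of $t$:
\begin{equation}\label{hard} \Lambda(Dt) \leq \log v(2t) + Cd(1+t).\end{equation}

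To prove \eqref{hard}, choose $(T|U)$ with $\Delta(T|U) \leq Dt$ and $\HH(T|U) \geq \Lambda(Dt) - d$. Write $T_u$ for $(T|U=u)$ and $\mathrm{KL}$ for the Kullback--Leibler divergence, and put
\[ c_u(x) := \frac14\sum_{i \geq 0}\lambda^{-i}\sum_{N \in \cN}\mathrm{KL}\big(2^i\cdot x + N \,\big\Vert\, 2^i\cdot T_u + N\big) \in [0,\infty].\]
For any variable $T'$ and any law $Q$, the mean of $\mathrm{KL}(x+N\Vert Q)$ over $x$ distributed as $T'$ is at least $\delta_N(T')$, with equality when $Q$ is the law of $T'+N$. Hence $\Delta(T') \leq \E c_u(T')$, with equality for $T' = T_u$. It follows that the set $B_u := \{x : c_u(x) \leq 2Dt\}$ has at most $v(2t)$ elements. It also follows, by Markov's inequality, that the event $\mathcal{E} := \{T \notin B_U\}$ has probability $q \leq \frac12$.

Revealing whether $\mathcal{E}$ occurs costs at most $\log 2$ in entropy and does not increase $\Delta$. If $q > 0$, the restriction of $(T|U)$ to $\mathcal{E}$ therefore has gauge at most $Dt/q$. By \eqref{crude},
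\begin{align*} \Lambda(Dt) - d &\leq \log 2 + (1-q)\log v(2t) + q\Lambda(Dt/q)\\ &\leq (1-q)\log v(2t) + q\Lambda(Dt) + Cd(1+t).\end{align*}
If $q = 0$ the terms containing $q\Lambda$ are absent. Since $1-q \geq \frac12$, we obtain \eqref{hard}.
\end{proof}

\section{Convex progressions}

We now deduce Theorem \ref{prog} from Theorem \ref{main}, which we shall apply both in $G$ and in a dual group. The group $G$ is again arbitrary. For a finitely supported function $\mu$ we write $\widehat\mu(\gamma) := \sum_x\mu(x)\gamma(x)$. The first two lemmas are standard in substance; compare \cite[Section 4]{green-sanders} and \cite[Sections 9--10]{sanders-survey}.

\begin{lemma}[Large spectrum]\label{spec}
Let $(X_\rho)$ be a Bourgain system of dimension $k$, let $0 < \rho \leq 1$, and let $M \geq k$ be an integer. There is $\rho' \in [\rho,2\rho]$ such that the uniform probability measure $\mu$ on $X_{\rho'}$ has the following property: if $|\widehat\mu(\gamma)| \geq \frac12$ and $y \in X_{\rho/M}$ then $|1-\gamma(y)| \leq 4k/M$.
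\end{lemma}

\begin{proof}
By the pigeonhole principle some $\rho' = (1+j/M)\rho$, $0 \leq j < M$, satisfies $|X_{\rho'+\rho/M}| \leq 2^{k/M}|X_{\rho'}|$. For $y \in X_{\rho/M}$ we then have
\[ |\widehat\mu(\gamma)|\,|1-\gamma(y)| \leq \sum_x|\mu(x) - \mu(x-y)| \leq 2(2^{k/M}-1) \leq 2k/M. \qedhere\]
\end{proof}

\begin{lemma}[A progression in a Bourgain system]\label{inside}
Let $(X_\rho)$ be a Bourgain system of dimension $k \geq 2$. Then $X_1$ contains a convex coset progression $P$ of dimension at most $Ck\log k$ with $|P| \geq k^{-Ck}|X_1|$.
\end{lemma}

\begin{proof}
Choose integers $l,r \leq Ck\log k$ such that $4^{l-2} \geq (8l)^k$ and $2^r > (192klr)^k$. Put $\rho := 1/(4l)$, $M := 24kr$ and $\theta := k/M$. Take $\mu$ from Lemma \ref{spec} and let $\Gamma := \{\gamma : |\widehat\mu(\gamma)| \geq \frac12\}$. For $0 \leq \vartheta \leq \frac16$, let $P_\vartheta$ be the set of $x$ for which there is a vector $\tilde x \in \R^\Gamma$ with $\Vert\tilde x\Vert_\infty \leq \vartheta$ and $\gamma(x) = e^{2\pi i\tilde x_\gamma}$ for all $\gamma \in \Gamma$. We call $\tilde x$ the \emph{lift} of $x$; it is unique. Lemma \ref{spec} shows that $X_{\rho/M} \subseteq P_\theta$, and so by \eqref{growth}
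\begin{equation}\label{ptheta} |P_\theta| \geq (8lM)^{-k}|X_1| > 2^{-r}|X_1|.\end{equation}

We claim that $P_{1/6} \subseteq X_1$. The $2l$-fold convolution $f$ of $\mu$ is supported on $X_1$, and $f(0) \geq 1/|X_1|$ by Cauchy--Schwarz. With respect to the Haar probability measure on $\widehat G$ we have $f(x) = \int\widehat\mu(\gamma)^{2l}\operatorname{Re}\gamma(x)\,d\gamma$, and by Parseval's identity
\[ \int_{\widehat G\setminus\Gamma}\widehat\mu^{\,2l} \leq 4^{1-l}/|X_\rho| \leq f(0)/4.\]
If $x \in P_{1/6}$ then $\operatorname{Re}\gamma(x) \geq \frac12$ on $\Gamma$, whence $f(x) \geq \frac38f(0) - \frac14f(0) > 0$. This proves the claim.

Let $\cL$ be the group generated by the lifts of the elements of $P_\theta$. It is free of finite rank, so there is a homomorphism $\phi : \cL \to G$ with $\gamma(\phi(z)) = e^{2\pi iz_\gamma}$ for all $z \in \cL$ and $\gamma \in \Gamma$. Each $z \in \cL$ with $\Vert z\Vert_\infty \leq \frac16$ is the lift of an element of the finite set $P_{1/6}$. Thus $\cL$ is a lattice in its real span. The set $P_0$ is a finite subgroup, and so
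\[ P := P_\theta = P_0 + \phi(\{z \in \cL : \Vert z\Vert_\infty \leq \theta\})\]
is a convex coset progression whose dimension is the rank of $\cL$.

Suppose that this rank is at least $r$. Among the lifts of elements of $P$, choose a basis $z_1,z_2,\dots$ of the span whose determinant has largest modulus. By Cramer's rule, all these lifts have coordinates in $[-1,1]$ with respect to this basis. The $2^r$ sets
\[ P + \sum_{i \leq r}3\epsilon_i\cdot\phi(z_i), \qquad \epsilon \in \{0,1\}^r,\]
lie in $P_{(1+3r)\theta} \subseteq P_{1/6}$, and they are disjoint because their lifts are. This contradicts \eqref{ptheta}.
\end{proof}

For the rest of the section let $|A+A| \leq K|A|$ and $k := \lceil C_1\log K\rceil$, where $C_1$ is a sufficiently large absolute constant. Small scales in the dual group control large sumsets in $G$, as follows.

\begin{lemma}[Iterated sumsets]\label{up}
For each $n \geq 1$ there is $A' \subseteq A$ with $|A'| \geq K^{-C}|A|$ and $|nA'-nA'| \leq (nk)^{Ck}|A|$.
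\end{lemma}

\begin{proof}
The group generated by $A$ has a finite quotient into which $nA-nA$ injects, so we may assume that $G$ is finite. Put $\alpha := |A|/|G|$ and
\[ \Gamma := \{\gamma : |\widehat{1_A}(\gamma)|^2 \geq |A|^2/2K\}.\]
We have $\sum_\gamma|\widehat{1_A}|^2 = |G||A|$, and $\sum_\gamma|\widehat{1_A}|^4 \geq |G||A|^3/K$ by Cauchy--Schwarz. Therefore $1/(2K\alpha) \leq |\Gamma| \leq 2K/\alpha$.

The set $\Gamma$ has many additive quadruples, by an argument of Shkredov \cite{shkredov}. Indeed, let $E$ be their number, and let $g := \sum_{\gamma\in\Gamma}c_\gamma\gamma$, where $|c_\gamma| = 1$ and $c_\gamma\widehat{1_A}(\gamma) \geq 0$. H\"older's inequality gives
\[ (2K)^{-1/2}|\Gamma||A| \leq \sum_{a \in A}g(a) \leq |A|^{3/4}(|G|E)^{1/4},\]
so $E \geq (2K)^{-3}|\Gamma|^3$. By the Balog--Szemer\'edi--Gowers theorem and Theorem \ref{main}, there are a Bourgain system $(Y_\rho)$ in $\widehat G$ of dimension $k$ and a character $\gamma_0$ such that
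\[ |Y_4| \leq K^C/\alpha, \qquad |\Gamma \cap (\gamma_0 + Y_{1/2})| \geq K^{-C}/\alpha.\]
Here $C$ does not depend on $C_1$.

Apply Lemma \ref{spec} to $(Y_\rho)$ with $\rho := 1/(8k)$ and $M := 16kn$, obtaining $\mu$. Let $\nu$ be the uniform probability measure on $Y_2$, and let $\omega$ be the convolution of two copies of $\nu$ and $2k$ copies of $\mu$. On $Y_1$ we have $\nu\ast\nu \geq |Y_1|/|Y_2|^2 \geq K^{-C}\alpha$, and therefore $\omega \geq K^{-C}\alpha$ on $Y_{1/2}$. Also $0 \leq \widehat\omega \leq \widehat\mu^{\,2k}$ as functions on $G$. Hence
\[ K^{-C}|A|^2 \leq \sum_\gamma|\widehat{1_A}(\gamma_0+\gamma)|^2\omega(\gamma) \leq \sum_{a,a' \in A}\widehat\mu(a-a')^{2k}.\]
If $C_1$ is large, the pairs with $|\widehat\mu(a-a')| < \frac12$ contribute at most half of the left-hand side. So for some $a'$ the set $A' := \{a \in A : |\widehat\mu(a-a')| \geq \frac12\}$ has at least $K^{-C}|A|$ elements.

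By Lemma \ref{spec} we have $|1-\gamma(x)| \leq \frac12$ whenever $x \in nA'-nA'$ and $\gamma \in Y_{\rho/M}$. Parseval's identity applied to the indicator function of $Y_{\rho/M}$ now gives $|nA'-nA'| \leq 4|G|/|Y_{\rho/M}|$, and the result follows from \eqref{growth}.
\end{proof}

The last ingredient is the observation that any subset of a discrete cube gives rise to a convex progression.

\begin{lemma}[Subsets of the cube]\label{zero-one}
Let $V \subseteq \{0,1\}^q\times\{1\}$ be non-empty. There is a convex body $Q \subseteq \R^{q+1}$, symmetric about $0$, with $Q \cap \Z^{q+1} = V \cup (-V) \cup \{0\}$.
\end{lemma}

\begin{proof}
Consider a lattice point in the convex hull of $V \cup (-V)$. If its last coordinate is $\pm1$ then it lies in the convex hull of $\pm V$, and being a vertex of the corresponding cube it belongs to $\pm V$. If its last coordinate is $0$ then all its coordinates lie in $[-\frac12,\frac12]$, so it is $0$. Take $Q$ to be a small closed neighbourhood of the convex hull.
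\end{proof}

\begin{proof}[Proof of Theorem \ref{prog}]
Let $(X_\rho)$ be given by Theorem \ref{main}. Applying Lemma \ref{inside} to $(X_{\rho/2})$, we obtain a convex coset progression $P \subseteq X_{1/2}$ of dimension at most $Ck\log k$ with $|P| \geq k^{-Ck}|A|$. Let $n := \lceil C_2k\log k\rceil$, with $C_2$ large. Take $A'$ from Lemma \ref{up} and put $B := A'-A'$. By Ruzsa's covering lemma, each of $A$ and $P$ is covered by $K^C$ translates of $B$.

Following Chang \cite{chang}, choose $g_1,\dots,g_s \in B$, with $s \leq n-1$ as large as possible, such that the $2^s$ sets $P + \sum_i\epsilon_ig_i$, $\epsilon \in \{0,1\}^s$, are disjoint. They lie in $P + (n-1)B$, so
\[ 2^s|P| \leq K^C|nB| \leq (nk)^{Ck}|A|.\]
If $C_2$ is large enough this forces $s < n-1$. By maximality, every element of $B$ lies in $P + P + \sum_i\epsilon_ig_i$ for some $\epsilon \in \{-1,0,1\}^s$.

Let $\phi : \Z^{2s+1} \to G$ send the standard basis to $g_1,\dots,g_s,-g_1,\dots,-g_s,0$. Put
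\[ V := \{z \in \{0,1\}^{2s}\times\{1\} : \phi(z) \in B+P+P\},\]
and let $Q$ be the body given by Lemma \ref{zero-one}. A sum of convex coset progressions is again one, as we see by taking the product of the bodies. So
\[ P' := \phi(Q \cap \Z^{2s+1}) + P + P\]
is a convex coset progression of dimension at most $Ck\log k$, and
\[ B \subseteq P' \subseteq B + 4P \subseteq A-A+X_2.\]
The first inclusion shows that $K^C$ translates of $P'$ cover $A$. The set on the right is covered by $K^C$ translates of $X_4$, so $|P'| \leq K^C|A|$.
\end{proof}

\section{Possible improvements}

The factor $\log\log 3K$ in Theorem \ref{prog} arises because Fourier analysis finds a progression in a Bourgain system of dimension $k$ only at radii around $k^{-C}$. The $O(\log k)$ dyadic scales above this are handled by Lemma \ref{zero-one}, at a cost of about $k$ dimensions each. By Theorem \ref{main}, the Polynomial Freiman--Ruzsa Conjecture is now equivalent to its special case for unit balls of Bourgain systems. What is missing is a way of finding linear structure in a bounded range of scales of such a system.

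We do not show that $X_1$ lies in a bounded sumset of $A$ and $-A$, so our argument says nothing about the polynomial form of Bogolyubov's lemma. We have also made no attempt to obtain a reasonable value of $C$, and the value that the proof gives is enormous.

\appendix

\section{Reduction of Theorem \ref{main} to the finite case}\label{app}

We may assume that $G$ is generated by $A$, so that it is countable. The quotients $G/j!\,G$ are finite, and the quotient map $\pi_j$ is injective on any given finite set once $j$ is large. For large $j$, apply Theorem \ref{finite} to $\pi_j(A)$ to obtain a seminorm $\Vert\cdot\Vert_j$ with balls $B_j(r)$. After passing to a subsequence we may suppose that
\[ \Vert x\Vert := \lim_j\Vert\pi_j(x)\Vert_j \in [0,\infty]\]
exists for every $x \in G$. This is a seminorm, and we put $X_\rho := \{x : \Vert x\Vert \leq \rho\}$. These sets are increasing and symmetric, contain $0$, and satisfy $X_\rho + X_{\rho'} \subseteq X_{\rho+\rho'}$. Any finite subset of $X_4$ injects into $B_j(16)$ for large $j$, so $|X_4| \leq K^C|A|$.

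Let $0 < \rho \leq 1$, and let $F \subseteq X_{2\rho}$ be maximal subject to $\Vert x-y\Vert > \rho$ for distinct $x,y \in F$. For large $j$ the sets $\pi_j(x) + B_j(\rho/2)$, $x \in F$, are disjoint subsets of $B_j(4\rho)$, and so $|F| \leq K^C$. By maximality $X_{2\rho} \subseteq F + X_\rho$. Hence $(X_\rho)_{\rho\in[0,4]}$ is a Bourgain system of dimension at most $C\log K$.

Finally, let $F \subseteq A$ be maximal subject to $\Vert x-y\Vert > 1$ for distinct $x,y \in F$. Then $A \subseteq F + X_1$, and for large $j$ we have
\[ |F| \leq |\pi_j(A) + B_j(\tfrac12)|/|B_j(\tfrac12)| \leq K^C.\]
This proves Theorem \ref{main}. \qed

\end{document}
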